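\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,enumitem,float}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\floatstyle{ruled}
\newfloat{algorithm}{tbp}{loa}
\floatname{algorithm}{Algorithm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bin}{\{0,1\}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\avgH}{\widetilde H_\infty}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\same}{\mathsf{same}}
\newcommand{\Sel}{\mathsf{Sel}}
\newcommand{\ACB}{\mathsf{ACB}}
\newcommand{\Supp}{\mathsf{Supp}}
\newcommand{\poly}{\mathrm{poly}}
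\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\pref}{\operatorname{prefix}}

\title{Non-Malleable Affine Extractors against Polynomial Tampering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct affine extractors over $\F_2$ that stay non-malleable when the source is tampered with by polynomial maps. Li and Zhong (2026) recently obtained negligible error at entropy $O(n/\log n)$ against a fixed number of \emph{affine} maps. Against $t$ maps of degree $\Delta$, our extractor outputs $m$ bits with error $\eps$ from entropy
\[
 K^{\Delta-1}\bigl((t+1)m+K\bigr),\qquad\text{where } K=\poly(t,\log(n/\eps)).
\]
\begin{itemize}
\item For every constant degree, polylogarithmic entropy suffices for negligible error. We know of no earlier explicit extractor over $\F_2$ that is non-malleable against all quadratic maps, even for the uniform source.
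\item At entropy $n^{\Omega(1)}$, the degree can be $\Omega(\log n/\log\log n)$ while the error stays negligible.
\end{itemize}
For affine tampering we also obtain error $2^{-(\rho/2t)^{O(1)}n}$ at entropy $(t+1)m+\rho n$. This turns the exponential dependence on $t$ and $1/\rho$ in the error exponent of Li and Zhong into a polynomial one. The term $(t+1)m$ is optimal.
\end{abstract}

\section{Introduction}

An affine source is the uniform distribution on an affine subspace of $\F_2^n$, and its entropy is the dimension of the subspace. An affine extractor is a single function whose output is almost uniform on all affine sources of large enough entropy. It is \emph{non-malleable} if its output on the source $X$ stays almost uniform for an adversary who sees its output on a modified source $T(X)$. Seedless non-malleable extractors were defined by Cheraghchi and Guruswami~\cite{CG14}, and the affine case was first studied by Chattopadhyay and Li~\cite{CL17}.

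The strongest low-error construction is due to Li and Zhong~\cite{LZ26}. Against a fixed number of affine maps, they obtain linear output and error $2^{-\Omega(n)}$ at each constant entropy rate. At entropy $C_\eta n/\log n$ they obtain $n^{1-\eta}$ bits with error $2^{-n^{1-\eta}}$. From these extractors they derive lower bounds for linear branching programs, decision trees, and resolution over parities.

\paragraph{Polynomial tampering.}
The next class of tampering functions after affine maps is the class of low-degree polynomial maps. Ball, Chattopadhyay, Liao, Malkin, and Tan~\cite{BCLMT20} handled it for the uniform source over large prime fields. Over $\F_2$, the arguments for affine tampering fail already in degree two. They repeatedly fix linear functions of $T(X)$, and they need the source to remain affine afterwards. In this paper we handle polynomial tampering over $\F_2$, with negligible error and for sources of polylogarithmic entropy.

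\subsection{Our Results}

Logarithms are binary. We write $U_m$ for $m$ uniform bits that are independent of all other variables, and $\approx_\eps$ for statistical distance at most $\eps$. A map has \emph{degree $\Delta$} if all its coordinates are polynomials of degree at most $\Delta$ over $\F_2$. \emph{Explicit} means computable in deterministic time polynomial in the input length, with an absolute exponent.

A polynomial map may fix some points and move others, so we state the definition without any hypothesis on fixed points.

\begin{definition}[Non-malleability against degree $\Delta$]\label{def:nm}
A function $F:\F_2^n\to\F_2^m$ is a \emph{$(k,\eps)$ $t$-non-malleable affine extractor against degree $\Delta$} if the following holds. For every affine source $X$ of entropy at least $k$ and all maps $T_1,\dots,T_t:\F_2^n\to\F_2^n$ of degree $\Delta$,
\[
 (F(X),Z_1,\dots,Z_t)\approx_\eps(U_m,Z_1,\dots,Z_t).
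\]
Here $Z_j=F(T_j(X))$ if $T_j(X)\ne X$, and otherwise $Z_j$ is a special symbol $\same$.
\end{definition}

For affine maps without fixed points, this is the requirement in~\cite{LZ26}. Our main result is the following.

\begin{theorem}[Polynomial tampering]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $n,t,\Delta,m$ be positive integers, let $0<\eps\le1/2$, and put $K=(2t\log(n/\eps))^C$. If
\[
 K^{\Delta-1}\bigl((t+1)m+K\bigr)\le k\le n,
\]
then there is an explicit $(k,\eps)$ $t$-non-malleable affine extractor $F:\F_2^n\to\F_2^m$ against degree $\Delta$.
\end{theorem}

For fixed $t$ and $\Delta$, the theorem gives $k/\polylog(n)$ output bits with error $n^{-\log n}$ whenever $k\ge\polylog(n)$. For any $\Delta$ and any $k\ge(\log n)^{C'\Delta}$, with $C'$ absolute, it gives $k^{0.99}$ bits with error $2^{-k^{\Omega(1/\Delta)}}$ against $k^{\Omega(1/\Delta)}$ tamperings. By Lemma~\ref{lem:flats}, the same function $F$ is also non-malleable on every nonempty variety defined by at most $(n-k)/(\Delta(k+1)^{\Delta-1})$ equations of degree $\Delta$.

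For affine tampering at high entropy, a variant of the construction has much smaller error.

\begin{theorem}[Affine tampering]\label{thm:affine}
There is an absolute constant $C$ with the following property. Let $n\ge2$ and $t,m\ge1$ be integers, let $0<\rho\le1$, and suppose that $E=(\rho/2t)^Cn$ is at least $\log n$. If
\[
 (t+1)m+\rho n\le k\le n,
\]
then there is an explicit $(k,2^{-E})$ $t$-non-malleable affine extractor $F:\F_2^n\to\F_2^m$ against degree one.
\end{theorem}

In~\cite[Theorem~3.17]{LZ26}, the output length and the error exponent at entropy $\rho n$ are both $n2^{-\Theta(t^2\log(2t)/\rho)}$. Theorem~\ref{thm:affine} implies both extractor theorems in the introduction of that paper. It attains their error $2^{-n^{1-\eta}}$ already at entropy $n^{1-\Omega(\eta)}$, and against $n^{\Omega(\eta)}$ tamperings.

The term $(t+1)m$ cannot be reduced. The outputs on $t+1$ distinct translates of $X$ are jointly $(t+1)\eps$-close to uniform, so $k\ge(t+1)m$ whenever $(t+1)\eps<1/2$. Table~\ref{tab:comparison} compares the parameters.

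\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}lllll@{}}
\toprule
Construction & Degree & Entropy $k$ & Output & $\log(1/\eps)$\\
\midrule
Li~\cite{Li23} & $1$ & $(1-\gamma)n$ & $\Omega(n)$ & $\Omega(n)$\\
Li--Zhong~\cite{LZ24b} & $1$ & $\polylog(n)$ & $k^{\Omega(1)}$ & $\Omega(\log n)$\\
Li--Zhong~\cite{LZ26} & $1$ & $\rho n$ & $2^{-O(1/\rho)}n$ & $2^{-O(1/\rho)}n$\\
Theorem~\ref{thm:affine} & $1$ & $\rho n$ & $0.49k$ & $(\rho/2)^{O(1)}n$\\
Theorem~\ref{thm:main} & $\Delta$ & $(\log n)^{O(\Delta)}$ or more & $k^{0.99}$ & $k^{\Omega(1/\Delta)}$\\
\bottomrule
\end{tabular}
\caption{Explicit non-malleable affine extractors over $\F_2$, for one tampering. Here $\gamma>0$ is a small absolute constant. The third and fourth rows require the last entry to be $\Omega(\log n)$.}
\label{tab:comparison}
\end{table}

\paragraph{What remains open.}
We do not reach the optimal tradeoff $k=O(m+\log(n/\eps))$, even for one affine tampering. For $\Delta\ge2$ we obtain neither linear output nor error $2^{-\Omega(k)}$. Theorem~\ref{thm:main} also says nothing about degrees above $\log k$.

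\subsection{Related Work}

\paragraph{Affine extractors.}
Bourgain~\cite{Bou07} obtained exponentially small error at every constant entropy rate. Li~\cite{Li16} reached polylogarithmic entropy with polynomially small error. Doron and Goodman~\cite{DG26} recently obtained error $2^{-n^{\Omega(1)}}$ at entropy $n^{4/5+\alpha}$, for every fixed $\alpha>0$. These results do not address tampering.

\paragraph{Nonlinear tampering.}
Chattopadhyay and Li~\cite{CL17} gave non-malleable extractors for the uniform source against local functions and small-depth circuits. A quadratic map can have every output depend on every input, and it need not belong to either class. The extractors of~\cite{BCLMT20} rest on exponential sum estimates that require a large field.

\paragraph{Correlation breakers.}
We follow the standard plan of generating an advice string and then applying a correlation breaker~\cite{Coh15,CGL16} built from alternating extraction~\cite{DP07}. Versions for linearly correlated inputs appear in~\cite{Li16,CL22}. Our breaker splits its input into two very unequal parts, as do the non-malleable codes for local tampering in~\cite{BDKM16}. It encodes the advice in message lengths, an idea familiar from non-malleable commitments~\cite{PR05}.

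\subsection{Overview of the Techniques}

\paragraph{The Li--Zhong argument.}
Li and Zhong compute seeds from the source by low-degree polynomials. In the analysis they guess these seeds and expand the event that the guess is correct into polynomial phases. They then apply the correlation bound for the XOR of majorities due to Chattopadhyay, Hatami, Lee, Lovett, Tal, and Viola~\cite{CHLLTV26}. We keep this device. We replace their correlation breaker, and we replace their sequence of iterations of geometrically decreasing length.

\paragraph{From affine maps to polynomial maps.}
Split a uniform input into a short part $z$ and a long part $w$, and extract from the two parts alternately, using linear extractors. For a fixed seed, a tampered message from the long part is a polynomial of degree $\Delta$ in $(z,w)$. Fixing its value would make $z$ and $w$ dependent. We instead fix all its coefficients as a polynomial in $z$. These are functions of $w$ alone, and there are only about $|z|^\Delta$ of them per bit. The two parts stay independent, and the tampered message becomes a function of $z$.

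The price is that $w$ becomes uniform on a variety, whereas the correlation bound needs an affine source. We show that the uniform distribution on a variety with few equations is exactly a convex combination of affine sources. The component can be sampled independently of the last seed, because that seed is a function of $z$.

\paragraph{Small entropy.}
The breaker needs a uniform linear image of the source. A linear extractor with logarithmic seed gives $\poly(n)$ candidate images, and at least half of them are uniform. We run one round of Feige's lightest bin protocol~\cite{Fei99}, which Li~\cite{Li13} brought to extractors. It selects polylogarithmically many candidates, and these include a uniform one except with negligible probability. The selection depends on the source. However, each outcome has an exact expansion in low-degree phases with small coefficient sum, so the outcome can be guessed like a seed.

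\subsection{Organization of the Paper}
Section~\ref{sec:prelim} contains the probabilistic tools, the decomposition of varieties, and the results that we quote. Section~\ref{sec:main} gives the construction and proves both theorems.

\section{Preliminaries}\label{sec:prelim}

We write $[t]=\{1,\dots,t\}$. Concatenation is denoted by $x\circ y$, and $\pref_s(x)$ consists of the first $s$ bits of $x$. The letter $C$ denotes an absolute constant that may differ between statements. All implied constants are absolute.

\subsection{Entropy and Conditioning}

We call $Y\in\bin^m$ \emph{$\delta$-uniform given $W$} if $(Y,W)\approx_\delta(U_m,W)$. The average conditional min-entropy~\cite{DORS08} is
\[
 \avgH(A\mid W)=-\log\E_w\max_a\Pr[A=a\mid W=w].
\]
Write $A\perp B\mid\cT$ for conditional independence. Suppose that this relation holds, and that we append to $\cT$ a $b$-bit function of $(A,\cT)$. Then the relation still holds, $\avgH(B\mid\cT)$ is unchanged, and $\avgH(A\mid\cT)$ drops by at most $b$.

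A function $L:\F_2^n\times\bin^s\to\F_2^m$ is a \emph{strong $(k,\eps)$ extractor} if $L(A,U_s)$ is $\eps$-uniform given the seed and $W$ whenever $\avgH(A\mid W)\ge k$. It is \emph{linear} if each map $L(\cdot,\sigma)$ is linear.

\begin{lemma}[Extraction with a partly revealed seed]\label{lem:step}
Let $L$ be a strong $(k,\eps)$ extractor, and suppose that $A\perp B\mid\cT$. Let the seed $S$ and the string $V\in\bin^e$ be functions of $(B,\cT)$, and suppose that $S$ is $\delta$-uniform given $\cT$. For each $v\in\bin^e$, let $\Theta_v$ be a function of $(A,\cT)$ with $\avgH(A\mid\Theta_v,\cT)\ge k$. Then $L(A,S)$ is $(\delta+2^e\eps)$-uniform given $(B,\Theta_V,\cT)$.
\end{lemma}

\begin{proof}
Let $\phi(\tau,v,\sigma)\in[0,1]$ be the distance between $(L(A,\sigma),\Theta_v)$ and $(U_m,\Theta_v)$ conditioned on $\cT=\tau$. By conditional independence, the distance in the conclusion equals
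\[
 \E\,\phi(\cT,V,S)\le\E\max_v\phi(\cT,v,S)\le\delta+\sum_v\E\,\phi(\cT,v,U_s)\le\delta+2^e\eps.\qedhere
\]
\end{proof}

\subsection{Polynomial Phases and Varieties}

A \emph{variety of degree $d$} is the common zero set of polynomials of degree at most $d$. For $f:\F_2^n\to\mathbb R$ and $d\ge1$, define
\[
 \|f\|_{[d]}=\min\Bigl\{\sum_Q|c_Q|\ :\ f=\sum_{\deg Q\le d}c_Q(-1)^Q\Bigr\}.
\]
This norm is submultiplicative and is at least $\max|f|$. If $T$ has degree $\Delta$, then $\|f(T(\cdot))\|_{[d\Delta]}\le\|f\|_{[d]}$. The indicator of a variety of degree $d$ is a product of factors $(1+(-1)^Q)/2$. Its norm is therefore at most one, however many equations there are.

Cohen and Tal~\cite{CT15} partition varieties into affine subspaces. We only need a convex combination, which allows a better dependence on the degree. The resampling in the proof is modeled on the cube measures of Host and Kra~\cite{HK05}.

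\begin{lemma}[Decomposing a variety]\label{lem:flats}
Let $\Omega\subseteq\F_2^N$ be a nonempty variety defined by $r$ equations of degree $\Delta$. If $N\ge h+\Delta r(h+1)^{\Delta-1}$, then the uniform distribution on $\Omega$ is a convex combination of affine sources of entropy $h$.
\end{lemma}

\begin{proof}
For a linear subspace $U$, let $\Omega_U=\{x:x+U\subseteq\Omega\}$. This set is a union of cosets of $U$.

We first show that $|\Omega_U|\ge2^h$ if $\dim U\le h$ and $\Omega_U\ne\varnothing$. Take a basis $(u_i)$ of $U$. For each defining polynomial $f$, expand $f(x+\sum_ic_iu_i)$ as a multilinear polynomial in the $c_i$. Then $x\in\Omega_U$ exactly when all the coefficients vanish. The coefficients of monomials of degree $\Delta$ do not depend on $x$, so they are zero. At most $r(h+1)^{\Delta-1}$ equations of degree $\Delta$ remain. The indicator of $\Omega_U$ is thus a nonzero polynomial of degree at most $N-h$. By the distance of Reed--Muller codes, it is nonzero on at least $2^h$ points.

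Now suppose that $\dim U<h$ and $\Omega_U\ne\varnothing$. Choose $(x,x')$ uniformly among the pairs in $\Omega_U^2$ for which $u=x+x'\notin U$. Every $x\in\Omega_U$ has $|\Omega_U|-|U|>0$ partners, so $x$ is uniform on $\Omega_U$. Given $u$, it is uniform on
\[
 \Omega_U\cap(\Omega_U+u)=\Omega_{U+\langle u\rangle}.
\]
Start from $U=\{0\}$, apply this step $h$ times, and split each resulting set into cosets.
\end{proof}

\subsection{Ingredients from Previous Work on Extractors}

\begin{lemma}[Linear seeded extractors]\label{lem:lext}
There is an absolute integer $C_0$ such that the following holds for positive integers $n,m,p$ with $p\ge\log n$ and $m+C_0p\le n$. There is an explicit linear strong $(m+C_0p,2^{-p})$ extractor $L$ with $n$ input bits, $m$ output bits, and seed length
\[
 s(n,p)=\lceil C_0\,p\log^3(2n/p)\rceil .
\]
Moreover, for every affine subspace of dimension at least $m+C_0p$, all but a $2^{-p}$ fraction of the maps $L(\cdot,\sigma)$ send it onto $\F_2^m$.
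\end{lemma}

\begin{proof}
We use the extractor of Chattopadhyay, Goodman, and Liao~\cite{CGL21}, as stated in~\cite[Theorem~2.13]{LZ26}. For positive integers $\tau,m',p'$ with $n\ge C(m'+p')$, it is linear and strong, and it extracts $m'$ bits from min-entropy $C(m'+p')$ with error $2^{-p'}$. Its seed length is at most
\[
 C\bigl(m'/\tau+\log n+p'+\log^2(\tau)(\log m'+p')\bigr).
\]
With $p'$ more bits of entropy and twice the error, it also works for average conditional min-entropy. Take $p'=4p$ and $\tau=\lceil n/p\rceil$, so that the seed has length $O(p\log^2(2n/p))$.

Concatenate such extractors with independent seeds. When $r$ output bits are still missing, the source has average conditional min-entropy at least $r+C_0p$ given the earlier seeds and outputs. For large $C_0$ we can then extract $\min\{r,\lceil r/C\rceil+p\}$ further bits. The number of steps is $O(\log(2n/p))$ and is at most $n$. The total error is at most $2n2^{-4p}\le2^{-p-1}$. The last assertion follows because an affine source that is not uniform has distance at least $1/2$ from uniform.
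\end{proof}

It will matter that $s(n,p)$ does not depend on the output length.

\begin{theorem}[Logarithmic seed~\cite{Li16}]\label{thm:li}
For $C\log^8n\le k\le n$, there is an explicit linear strong extractor for min-entropy $k$ with seed length $O(\log n)$, output length $\lfloor\sqrt k\rfloor$, and error $1/4$. In particular, at least half of its seeds give a surjective map on any given affine subspace of dimension at least $k$.
\end{theorem}

\begin{theorem}[Correlation bound~{\cite{CHLLTV26}; see~\cite[Lemma~3.8]{LZ26}}]\label{thm:hard}
For all $d,m,p\ge1$, there is an explicit $\Phi:\F_2^\nu\to\F_2^m$ with $\nu=O(d^2(m+p))$ such that
\[
 \bigl|\E_y(-1)^{\langle v,\Phi(y)\rangle+Q(y)}\bigr|\le2^{-p}
\]
for every $v\ne0$ and every polynomial $Q$ of degree at most $d$.
\end{theorem}

The function $\Phi$ applies a good linear code to majorities of disjoint blocks. The next statement is \cite[Lemma~3.16]{LZ26}, which builds on~\cite{CL22}, with the costs computed in \cite[Section~3.6.2]{LZ26}. The seed is taken to be a prefix of the input, and \cite[Lemma~2.6]{LZ26} supplies the required decomposition of the source.

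\begin{theorem}[Affine correlation breaker]\label{thm:acb}
If $N\ge(2t)^C(a+\nu+p+\log N)$, there is an explicit $\ACB:\F_2^N\times\bin^a\to\F_2^\nu$ with the following property. Let $T_1,\dots,T_t$ be affine maps, and let $\alpha_0\notin\{\alpha_1,\dots,\alpha_t\}$. Then $\F_2^N$ has a partition into affine subspaces such that, outside parts of total measure $2^{-p}$, the map $\ACB(y,\alpha_0)$ is affine and surjective on each part and every $\ACB(T_j(y),\alpha_j)$ is constant on it.
\end{theorem}

The last ingredient is used only for Theorem~\ref{thm:affine}.

\begin{theorem}[{\cite{LZ24a}; see~\cite[Lemma~3.6 and Theorem~2.16]{LZ26}}]\label{thm:cond}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For $0<\rho\le1/2$, there are $\poly(1/\rho)$ explicit linear maps $B_i:\F_2^n\to\F_2^q$, with $q\ge n/\poly(1/\rho)$, such that every affine source of entropy $\rho n$ has an image of entropy at least $q/2$ under one of them.
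\item There is an explicit affine extractor on $\F_2^q$ for entropy $q/2$ that has constant degree, output length $\Omega(q)$, and error $2^{-\Omega(q)}$.
\end{enumerate}
\end{theorem}

\section{Non-Malleable Affine Extractors}\label{sec:main}

We first build the correlation breaker, which needs a uniform input. We then select linear images of the source, generate the advice, lengthen the output, and set the parameters.

\subsection{A Correlation Breaker for Polynomial Tampering}

The breaker has to tolerate two kinds of side information. A polynomial phase of degree $d$ accounts for guessed seeds. A leak of $r$ polynomials of degree $\Delta$ will let us lengthen the output.

\begin{definition}\label{def:breaker}
A function $G:\F_2^N\times\bin^a\to\F_2^m$ is a \emph{$(t,\Delta,d,r,\eps)$ breaker} if, for uniform $Y\in\F_2^N$,
\begin{equation}\label{eq:breaker}
 \Bigl|\E\,(-1)^{\langle v,G(Y,\alpha_0)\rangle+Q(Y)}\,
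 \Gamma\bigl(P(Y),(G(T_j(Y),\alpha_j))_{j\in[t]}\bigr)\Bigr|\le\eps
\end{equation}
for all choices of the following data:
\begin{itemize}
\item maps $T_1,\dots,T_t:\F_2^N\to\F_2^N$ and $P:\F_2^N\to\F_2^r$ of degree $\Delta$;
\item advice strings with $\alpha_0\notin\{\alpha_1,\dots,\alpha_t\}$;
\item a vector $v\ne0$, a polynomial $Q$ of degree at most $d$, and a function $\Gamma$ with values in $[-1,1]$.
\end{itemize}
\end{definition}

The bound covers fewer than $t$ tamperings, since $\Gamma$ may ignore arguments. It also holds when $Y$ is a uniform affine image of an affine source $X$, and $T_j,P,Q$ are polynomial maps of $X$ of the stated degrees. To see this, partition $\Supp(X)$ into affine subspaces on which the map to $Y$ is a bijection. On each of them $X$ is an affine function of $Y$, so no degree increases. The same remark applies to Theorem~\ref{thm:hard}.

For affine tampering, a breaker follows directly from the quoted results.

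\begin{lemma}\label{lem:affbreaker}
There is an explicit $(t,1,d,0,2^{-p})$ breaker with advice length $a$, output length $m$, and input length at most $(2td)^C(a+m+p)$.
\end{lemma}

\begin{proof}
Let $G(y,\alpha)=\Phi(\ACB(y,\alpha))$, using Theorems~\ref{thm:hard} and~\ref{thm:acb} with $p+1$ in place of $p$. On each nonexceptional part, the factor $\Gamma$ is constant and the argument of $\Phi$ is a uniform affine image. Theorem~\ref{thm:hard} bounds the average over that part by $2^{-p-1}$. The exceptional parts contribute at most $2^{-p-1}$.
\end{proof}

\begin{theorem}[Breaker for polynomial tampering]\label{thm:breaker}
Let $t,\Delta,d,a,m\ge1$, $r\ge0$, and $0<\eps\le1/2$. Put $\ell=a+m+\lceil\log(N/\eps)\rceil$. If
\[
 N\ge(r+1)(2td\ell)^{C\Delta},
\]
then there is an explicit $(t,\Delta,d,r,\eps)$ breaker $G:\F_2^N\times\bin^a\to\F_2^m$.
\end{theorem}

\subsubsection{Construction}

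Put $p=2\ell$. Define a short and a long seed length by
\[
 s_0=s(N,p),\qquad s_1=s(N,p+ts_0)\ge s_0.
\]
Let $\Phi:\F_2^\nu\to\F_2^m$ be given by Theorem~\ref{thm:hard} for degree $d$ and correlation $2^{-p}$. Take the following four extractors on $N$ bits from Lemma~\ref{lem:lext}. Shorter sources are padded with zeros.
\begin{center}
\begin{tabular}{@{}llll@{}}
\toprule
Extractor & Seed length & Output length & Error\\
\midrule
$L_0$ & $s_0$ & $s_0$ & $2^{-p}$\\
$L_1$ & $s_1$ & $s_0$ & $2^{-p-ts_0}$\\
$L_2$ & $s_0$ & $s_1$ & $2^{-p}$\\
$L_3$ & $s_0$ & $\nu$ & $2^{-p}$\\
\bottomrule
\end{tabular}
\end{center}
There are $b=2a+1$ rounds. The short part of the input has length $q=(t+1)bs_1+s_1+C_0p$. Since $\log N\le\ell$, the numbers $s_0,s_1,\nu,q$ are all at most $(2td\ell)^{O(1)}$.

\begin{algorithm}[H]
\caption{The breaker $G(y,\alpha)$}\label{alg:breaker}
\textbf{Input:} $y=z\circ w$ with $z\in\F_2^q$ and $w\in\F_2^{N-q}$, and advice $\alpha\in\bin^a$.
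\begin{enumerate}
\item Let $\beta=\alpha\circ\bar\alpha\circ0\in\bin^b$, where $\bar\alpha$ is the bitwise complement of $\alpha$.
\item Let $S_1=\pref_{s_{\beta_1}}(z)$.
\item For $i=1,\dots,b-1$, compute $R_i=L_{\beta_i}(w,S_i)$ and $S_{i+1}=\pref_{s_{\beta_{i+1}}}\bigl(L_2(z,R_i)\bigr)$.
\item Compute $R_b=L_3(w,S_b)$ and output $\Phi(R_b)$.
\end{enumerate}
\end{algorithm}

\subsubsection{Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:breaker}]
Fix the data in Definition~\ref{def:breaker}, and let $z\circ w$ be uniform. Write $T_j(z\circ w)=z^j\circ w^j$, where $T_0$ is the identity. A superscript $j$ marks the variables of Algorithm~\ref{alg:breaker} on input $z^j\circ w^j$ and advice $\alpha_j$.

\paragraph{Coefficient lists.}
A map $f(z,w)$ of degree $\Delta$ with $c$ output bits can be written as
\[
 f(z,w)=\sum_{|I|\le\Delta}f_I(w)\prod_{i\in I}z_i.
\]
Its \emph{coefficient list} $(f_I(w))_I$ consists of at most $c(q+1)^\Delta$ polynomials in $w$ of degree at most $\Delta$. The value of this list, together with $z$, determines $f(z,w)$.

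Let $\cT_1$ consist of the coefficient lists of $P$ and of $z^1,\dots,z^t$. If we replace the seed $S_i^j$ by a constant, then $R_i^j$ becomes a linear function of $w^j$, and hence a map of degree $\Delta$ in $(z,w)$. Let $\Theta_i^j$ be the coefficient list of this map, for the constant equal to the actual value of $S_i^j$. Thus $\Theta_i^j$ is a function of $(w,S_i^j)$, and $R_i^j$ is a function of $(z,\Theta_i^j)$. All the lists together have length at most
\[
 r_*=\bigl(r+tq+(t+1)b(s_0+\nu)\bigr)(q+1)^\Delta\le(r+1)(2td\ell)^{O(\Delta)}.
\]
Put $h=\nu+C_0p$. If the constant $C$ in the theorem is large enough, then
\begin{equation}\label{eq:budget}
 N-q\ge r_*+s_0+C_0(p+ts_0)
 \qquad\text{and}\qquad
 N-q\ge h+\Delta r_*(h+1)^{\Delta-1}.
\end{equation}

\paragraph{The order of conditioning.}
Let $J_i$ be the set of $j\in[t]$ such that $\beta^0_{i'}=1$ and $\beta^j_{i'}=0$ for some $i'<i$. Then $J_1=\varnothing$. Also $J_b=[t]$, because $\alpha_j\ne\alpha_0$ and $\beta$ contains both the advice and its complement. For $1\le i<b$, define
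\begin{align*}
 \cT_i'&=\Bigl(\cT_i,\ (S_i^j)_{j\notin J_i},\ (\Theta_i^j)_{j\in J_{i+1}},\ (S_{i+1}^j)_{j\in J_{i+1}}\Bigr),\\
 \cT_{i+1}&=\Bigl(\cT_i',\ (\Theta_i^j)_{j\notin J_{i+1}}\Bigr).
\end{align*}
Complements are taken in $\{0,\dots,t\}$. So $\cT_i$ contains all seeds and lists of the rounds before $i$, and it contains $S_i^j$ for $j\in J_i$. In particular, every $S_i^j$ is a function of $(z,\cT_i)$.

Read the entries in the displayed order. Each seed is a function of $z$ and the preceding entries, and each list is a function of $w$ and the preceding entries. Hence $z$ and $w$ are independent given any of these tuples. The average conditional min-entropy of $z$ stays at least $q-(t+1)bs_1=s_1+C_0p$, and that of $w$ stays at least $N-q-r_*$. The second bound depends only on the lengths of the lists, so it also holds for lists computed from other fixed values of the seeds. With Eqn.~\eqref{eq:budget}, this verifies the entropy hypothesis in both applications of Lemma~\ref{lem:step} below.

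\paragraph{The seeds stay uniform.}
We prove by induction that
\begin{equation}\label{eq:invariant}
 S_i^0\text{ is $\delta_i$-uniform given }\cT_i,\qquad\text{where }\delta_i=2(i-1)2^{-p}.
\end{equation}
For $i=1$, the seed is a prefix of $z$, and $\cT_1$ is a function of $w$.

Assume Eqn.~\eqref{eq:invariant} for some $i<b$. Apply Lemma~\ref{lem:step} with $A=w$, $B=z$, $\cT=\cT_i$, $S=S_i^0$, and
\[
 V=(S_i^j)_{j\in J_{i+1}\setminus J_i},\qquad \Theta_V=(\Theta_i^j)_{j\in J_{i+1}}.
\]
If $\beta_i^0=0$, then $V$ is empty and $L_0$ has error $2^{-p}$. If $\beta_i^0=1$, then all seeds in $V$ are short. In this case $V$ has at most $ts_0$ bits and $L_1$ has error $2^{-p-ts_0}$. In both cases $R_i^0$ is $(\delta_i+2^{-p})$-uniform given $(z,\Theta_V,\cT_i)$. This tuple determines $\cT_i'$, so the same holds given $\cT_i'$.

The string $R_i^0$ is a function of $(w,\cT_i')$. Apply Lemma~\ref{lem:step} to $L_2$ with $A=z$, $B=w$, $\cT=\cT_i'$, and $S=R_i^0$, taking $V$ and $\Theta$ empty. It shows that $S_{i+1}^0$ is $\delta_{i+1}$-uniform given $(w,\cT_i')$. This tuple determines $\cT_{i+1}$, which completes the induction.

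\paragraph{The last round.}
Since $J_b=[t]$, the tuple $\cT_b$ contains $S_b^1,\dots,S_b^t$. Let $\cT=(\cT_b,(\Theta_b^j)_{j\in[t]})$. The new entries are functions of $(w,\cT_b)$. Hence $z\perp w\mid\cT$, and $S_b^0$ is still $\delta_b$-uniform given $\cT$.

A value of $\cT$ specifies the seed of every list in $\cT$. So, given $\cT$, the variable $w$ is uniform on a variety defined by at most $r_*$ equations of degree $\Delta$. By Lemma~\ref{lem:flats} and Eqn.~\eqref{eq:budget}, we can sample $w$ in two steps. First choose an affine subspace $W$ of dimension $h$ inside this variety, independently of $z$ given $\cT$. Then choose $w$ uniformly in $W$.

The seed $S_b^0$ is $\delta_b$-uniform given $(\cT,W)$. By Lemma~\ref{lem:lext}, the map $L_3(\cdot,S_b^0)$ therefore sends $W$ onto $\F_2^\nu$, except with probability $\delta_b+2^{-p}$. Fix $(\cT,W,z)$ for which it does. As $w$ ranges over $W$, the values of $P$ and of $R_b^1,\dots,R_b^t$ are constant, so the factor $\Gamma$ in Eqn.~\eqref{eq:breaker} is constant. The string $R_b^0$ is a uniform linear image of $w$, and $Q$ has degree at most $d$ in $w$. Theorem~\ref{thm:hard} bounds the average over $W$ by $2^{-p}$.

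In total, the left side of Eqn.~\eqref{eq:breaker} is at most $(4a+2)2^{-2\ell}\le2^{-\ell}\le\eps$, where we used $\ell\ge a+2$.
\end{proof}

\subsection{Selecting a Uniform Linear Image}

\begin{definition}[Selector]
A \emph{$(k,\eta)$ selector} of \emph{width} $\lambda$, \emph{cost} $g$, \emph{degree} $d$, and \emph{row length} $N$ consists of two explicit objects. The first is a family of linear maps $A_j:\F_2^n\to\F_2^N$, indexed by the strings $j$ of some length at most $g$. The second is a function $\Sel$ that assigns to each $x\in\F_2^n$ a set of at most $\lambda$ indices. They must satisfy the following conditions.
\begin{enumerate}[label=(\roman*)]
\item Let $X$ be an affine source of entropy at least $k$, and call $j$ \emph{good} if $A_jX$ is uniform. Then $\Sel(X)$ contains a good index with probability at least $1-\eta$.
\item $\sum_I\|\one[\Sel(\cdot)=I]\|_{[d]}\le2^g$.
\end{enumerate}
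\end{definition}

Condition (ii) implies that $\Sel$ takes at most $2^g$ values. We may always increase the cost, or shorten the rows by truncation.

\subsubsection{Polylogarithmic Entropy}

\begin{lemma}\label{lem:bins}
Let $p\ge\max\{2,\log n\}$ and $(Np)^C\le k\le n$. There is a $(k,2^{-p})$ selector of row length $N$ whose width, cost, and degree are $p^{O(1)}$, independently of $N$.
\end{lemma}

\begin{proof}
We use the maps $A_j$ given by the seeds in Theorem~\ref{thm:li}. Pad the seed so that their number $D=\poly(n)$ is a sufficiently large power of two. Choose the remaining parameters as follows.
\begin{itemize}
\item Let $b=O(p)$ be even, with $b\ge p+\log D+1$.
\item Let $\lambda$ be the power of two in $[8b^2,16b^2)$, and let $M=D/\lambda\ge2$.
\item Let $G_0$ be a $(b,1,1,0,D^{-b})$ breaker from Lemma~\ref{lem:affbreaker} with advice length $\log D$ and output length $\log M$. Its input length is $N_0=p^{O(1)}$.
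\end{itemize}
The hypothesis on $k$ lets the maps $A_j$ have $\max\{N,N_0\}$ outputs. In this proof, an index is good if this whole image is uniform. At least half of the indices are good.

On input $x$, put index $j$ in the bin $G_0(\pref_{N_0}(A_jx),j)$. Number the bins $1,\dots,M$, and call a bin \emph{light} if it has at most $\lambda$ members. Some bin is light, by averaging. Let $\Sel(x)$ be the content of the first light bin. Write $e_{j,u}(x)$ for the indicator that $j$ lies in bin $u$.

\paragraph{Every bin receives a good index.}
Let $Y_u=\sum_{j\text{ good}}e_{j,u}(X)$, and let $\mu\ge\lambda/2\ge4b^2$ be the number of good indices divided by $M$. Expand $(Y_u-\mu)^b$ into at most $D^b$ products of factors $e_{j,u}-1/M$.

Suppose first that the good indices chose their bins independently and uniformly. Then only products in which no index occurs exactly once would contribute. There are at most $b^b$ patterns of equalities among the $b$ indices. Each contributing pattern has at most $b/2$ classes, and each class contributes a factor of at most $\mu$. The $b$-th moment would thus be at most $b^b\mu^{b/2}$.

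In fact, each product is a combination of characters of the bins of at most $b$ good indices, with absolute coefficient sum at most one. By Eqn.~\eqref{eq:breaker}, each nontrivial character has expectation at most $D^{-b}$ in absolute value. The true moment therefore exceeds the ideal one by at most $1$, and
\[
 \Pr[Y_u=0]\le\frac{b^b\mu^{b/2}+1}{\mu^b}\le2^{1-b}.
\]
A union bound over the bins proves condition (i).

\paragraph{The outcomes have small norm.}
Each $e_{j,u}$ depends on $N_0$ linear forms, so it has degree at most $N_0$ over $\F_2$. Following Razborov~\cite{Raz87}, take independent uniform bits $c_{u,i,J}$ and define over $\F_2$
\[
 \pi_{u,i}(x)=\sum_{|J|=\lambda+1}c_{u,i,J}\prod_{j\in J}e_{j,u}(x)\qquad(1\le i\le\log(2M)).
\]
If bin $u$ is light at $x$, then all $\pi_{u,i}(x)$ vanish. Otherwise they all vanish with probability exactly $1/(2M)$.

Fix a bin $u$ and a set $I$ with $|I|\le\lambda$. Consider the equations
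\[
 e_{j,u}(x)=\one[j\in I]\quad\text{for all }j,
 \qquad
 \prod_i\bigl(1+\pi_{u',i}(x)\bigr)=0\quad\text{for all }u'<u.
\]
They define a random variety of degree $d=(\lambda+1)N_0\log(2M)$. Let $f_{u,I}$ be the indicator that $u$ is the first light bin and has content $I$. The expected indicator of the variety is exactly $(1-1/(2M))^{u-1}f_{u,I}$. This factor is at least $1/2$, so $\|f_{u,I}\|_{[d]}\le2$. Summing over $u$ and $I$ bounds the sum in condition (ii) by $2M(D+1)^\lambda\le2^{p^{O(1)}}$.
\end{proof}

\subsubsection{High Entropy}

At high entropy there is a selector whose cost is nearly linear in the error exponent.

\begin{lemma}\label{lem:dense}
Let $0<\rho\le1$ and $\log n\le p<n$, and suppose that $s=s(n,p+1)\le(\rho/2)^Cn$. There is a $(\rho n,2^{-p})$ selector of width $\lambda=(2/\rho)^{O(1)}$, cost $\lambda s$, constant degree, and row length $\lfloor\rho n/2\rfloor$.
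\end{lemma}

\begin{proof}
Let $B_1,\dots,B_\lambda$ be the maps of Theorem~\ref{thm:cond}(i) for the rate $\rho/2$. Let $F_0$ be the extractor of part (ii), truncated to $s$ bits. For large $C$, it has enough output bits and its error is at most $2^{-p-1}$. Let $L$ be given by Lemma~\ref{lem:lext} with output length $\lfloor\rho n/2\rfloor$ and error $2^{-p-1}$. Define
\[
 A_j=L(\cdot,j),\qquad\Sel(x)=\{F_0(B_ix):i\in[\lambda]\}.
\]
For some $i$, the index $F_0(B_iX)$ is $2^{-p-1}$-close to uniform. It is therefore good except with probability $2^{-p}$. The fibers of $x\mapsto(F_0(B_ix))_i$ are at most $2^{\lambda s}$ varieties of constant degree, and $\Sel$ is constant on each of them. This gives condition (ii).
\end{proof}

\subsection{Advice Generation and the Extractor}

We say that an extractor as in Definition~\ref{def:nm} \emph{tolerates leakage $r$} if $F(X)$ is $\eps$-uniform given $(Z_1,\dots,Z_t,P(X))$ for every map $P:\F_2^n\to\F_2^r$ of degree $\Delta$.

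\begin{proposition}[Combining a selector and a breaker]\label{prop:combine}
Suppose that there is a $(k,\eps/8)$ selector of width $\lambda$, degree $d$, integer cost $g$, and row length at least $\ell$, where $k\le n$ and
\[
 m+\log(32tn/\eps)\le g\le n,\qquad
 \ell=\bigl\lceil g\,(2\lambda t\Delta\log(2n/g))^C\bigr\rceil.
\]
Suppose also that there is an explicit $(t,\Delta,d\Delta,r,2^{-\ell})$ breaker $G$ with advice length $\ell$, output length $m$, and input length $N\le k-\ell$. Then there is an explicit $(k,\eps)$ $t$-non-malleable affine extractor against degree $\Delta$ that outputs $m$ bits and tolerates leakage $r$.
\end{proposition}

Put $p=2g$. The construction uses three further subroutines.
\begin{itemize}
\item The extractor $L$ of Lemma~\ref{lem:lext} with output length $N$ and error $2^{-p}$. Pad its seed to a length $s$ with $3g\le s=O(g\log^3(2n/g))$.
\item A $(\lambda,1,\Delta,0,2^{-s-p-1})$ breaker $G'$ from Lemma~\ref{lem:affbreaker}, with the selector's indices as advice and with output length $s$. Its input length is $N'=(2\lambda\Delta)^{O(1)}s$. Truncate the maps $A_j$ to $N'$ outputs.
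\item The linear hash $h_\sigma(x)=\sum_{i=1}^nx_i\sigma^{i-1}$, where $\sigma\in\F_{2^s}$. For $x\ne0$, it vanishes for at most a fraction $n2^{-s}\le2^{-p}$ of the seeds $\sigma$.
\end{itemize}
We choose the constant $C$ so large that
\begin{equation}\label{eq:ell}
 \ell\ge(t+1)(g+\lambda N'+s)+g+C_0p.
\end{equation}

\begin{algorithm}[H]
\caption{The non-malleable affine extractor $F(x)$}
\textbf{Input:} $x\in\F_2^n$.
\begin{enumerate}
\item Compute $I=\Sel(x)$.
\item Compute the seed $\sigma(x)=\sigma_I(x)$, where $\sigma_I(x)=\bigoplus_{j\in I}G'(A_jx,j)$.
\item Compute the advice $\alpha(x)=\sigma(x)\circ h_{\sigma(x)}(x)$, padded with zeros to length $\ell$.
\item Output $G\bigl(L(x,\sigma(x)),\alpha(x)\bigr)$.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Proposition~\ref{prop:combine}]
Fix the source $X$ and the maps $T_1,\dots,T_t,P$, and let $T_0$ be the identity. Call a seed $\sigma$ \emph{full} if $L(X,\sigma)$ is uniform. Call $x$ \emph{bad} if $\sigma(x)$ is not full, or if for some $j$ we have $T_j(x)\ne x$ and $\alpha(T_j(x))=\alpha(x)$.

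\paragraph{Few inputs are bad.}
Fix a set $I$ of at most $\lambda$ indices that contains a good one. We do not condition on the event $\Sel(X)=I$. For every $v\ne0$ and every real function $f$, the guarantee of $G'$ gives
\[
 \bigl|\E(-1)^{\langle v,\sigma_I(X)\rangle}f(X)\bigr|\le2^{-s-p-1}\|f\|_{[\Delta]}.
\]
Let $(f_\sigma)$ be any family of functions with $\|f_\sigma\|_{[\Delta]}\le2$. Expanding $\one[\sigma_I(X)=\sigma]$ in characters and summing over $\sigma$, we get
\begin{equation}\label{eq:seed}
 \E f_{\sigma_I(X)}(X)\le\E f_{U_s}(X)+2^{-p}.
\end{equation}
We use $t+1$ families of indicators. In the first, $f_\sigma$ is the constant $\one[\sigma\text{ is not full}]$. The others are, for $j\in[t]$,
\[
 f_\sigma(x)=\one[h_\sigma(x+T_j(x))=0]-\one[T_j(x)=x].
\]
Each of these is a difference of indicators of varieties of degree $\Delta$. For all $t+1$ families, the right side of Eqn.~\eqref{eq:seed} is at most $2^{1-p}$.

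Equal advice strings have equal seeds and equal hash values. So every bad $x$ satisfies $f_{\sigma(x)}(x)=1$ in one of the families. A union bound over the values of $\Sel$ gives
\begin{equation}\label{eq:bad}
 \Pr[X\text{ is bad}]\le\eps/8+2^g(t+1)2^{1-p}\le\eps/4.
\end{equation}

\paragraph{The advice has small norm.}
Partition $\F_2^n$ first by the value $I$ of $\Sel(x)$. Refine by the values of $A_jx$ for $j\in I$, which determine $\sigma(x)$, and then by the hash value. The advice is constant on each cell. Each cell is the intersection of a level set of $\Sel$ with an affine subspace, and there are at most $2^{\lambda N'+s}$ cells for each $I$. Hence
\[
 \sum_{\alpha_0}\|\one[\alpha(\cdot)=\alpha_0]\|_{[d]}\le2^{g+\lambda N'+s}.
\]
For a tuple $\vec\alpha=(\alpha_0,\dots,\alpha_t)$, let $\chi_{\vec\alpha}(x)=\prod_{j=0}^t\one[\alpha(T_j(x))=\alpha_j]$. Then
\begin{equation}\label{eq:advicenorm}
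 \sum_{\vec\alpha}\|\chi_{\vec\alpha}\|_{[d\Delta]}\le2^{(t+1)(g+\lambda N'+s)}.
\end{equation}

\paragraph{Guessing the advice.}
Write $Z=(Z_1,\dots,Z_t)$. Let $\phi$ be a $[0,1]$-valued test on $(F(X),Z,P(X))$, and expand it in characters of its first argument:
\[
 \phi(y,\cdot)=\sum_v(-1)^{\langle v,y\rangle}\phi_v(\cdot),\qquad|\phi_v|\le1.
\]
The advantage of the test is the absolute value of $\E(\phi-\phi_0)(F(X),Z,P(X))$.

Define $Z_j^*=\same$ if $\alpha(T_j(X))=\alpha(X)$, and $Z_j^*=F(T_j(X))$ otherwise. Replace $Z$ by $Z^*$, and multiply the integrand by the indicator that $\sigma(X)$ is full. The integrand lies in $[-1,1]$ and changes only on bad inputs. By Eqn.~\eqref{eq:bad}, the expectation changes by at most $\eps/2$. It becomes
\[
 \sum_{v\ne0}\ \sum_{\vec\alpha:\ \sigma_0\text{ full}}
 \E\Bigl[\chi_{\vec\alpha}(X)(-1)^{\langle v,F(X)\rangle}\phi_v(Z^*,P(X))\Bigr],
\]
where $\sigma_j$ denotes the seed contained in $\alpha_j$.

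Fix one term. Wherever $\chi_{\vec\alpha}=1$, we have $F(T_j(x))=G(L(T_j(x),\sigma_j),\alpha_j)$, so we may substitute this expression. The input $L(X,\sigma_0)$ is a uniform linear image of $X$. The other inputs $L(T_j(X),\sigma_j)$ have degree $\Delta$ in $X$. An index $j\ge1$ with $\alpha_j=\alpha_0$ contributes only the constant $\same$.

Now expand $\chi_{\vec\alpha}$ in phases of degree $d\Delta$ and apply Eqn.~\eqref{eq:breaker} to each phase. The term is at most $2^{-\ell}\|\chi_{\vec\alpha}\|_{[d\Delta]}$ in absolute value. By Eqns.~\eqref{eq:ell} and~\eqref{eq:advicenorm}, the whole sum is at most $2^{m-g}\le\eps/2$.
\end{proof}

\subsection{Increasing the Output Length}

We reuse a short output as a seed for the source itself, following Shaltiel~\cite{Sha08}.

\begin{lemma}\label{lem:long}
Put $p=\lceil\log(2n/\eps)\rceil$ and $s=s(n,p)$, and assume that $(t+1)m+t+C_0p\le k\le n$. Let $F_0:\F_2^n\to\bin^s$ be a $(k,\eps_0)$ $t$-non-malleable affine extractor against degree $\Delta$ that tolerates leakage $(t+1)m$, where $\eps_0=2^{-(t+1)(s+1)-p}$. Let $L$ be given by Lemma~\ref{lem:lext} with $m$ output bits and error $2^{-p}$. Then $F(x)=L(x,F_0(x))$ is a $(k,\eps)$ $t$-non-malleable affine extractor against degree $\Delta$.
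\end{lemma}

\begin{proof}
Let $Z^0$ and $Z$ be the tuples of tampered outputs of $F_0$ and $F$. For a possible value $\zeta$ of $Z^0$, let $P_\zeta(x)$ be the tuple whose $j$-th entry is $L(T_j(x),\zeta_j)$, or $\same$ if $\zeta_j=\same$. Thus $Z=P_{Z^0}(X)$.

Fix a seed $\sigma$, a value $\zeta$, and a test set $\mathcal A$. Let $\mathcal E$ be the event that $Z^0=\zeta$ and $(L(X,\sigma),P_\zeta(X))\in\mathcal A$. This pair is determined by at most $(t+1)m$ polynomials of degree $\Delta$. The leakage guarantee therefore gives
\[
 \bigl|\Pr[F_0(X)=\sigma\text{ and }\mathcal E]-2^{-s}\Pr[\mathcal E]\bigr|\le\eps_0.
\]
Summing over the at most $2^{(t+1)(s+1)}$ pairs $(\sigma,\zeta)$, we obtain
\[
 (F(X),Z)\approx_{2^{-p}}(L(X,U_s),Z).
\]
The tuple $Z$ takes at most $2^{t(m+1)}$ values, so $\avgH(X\mid Z)\ge m+C_0p$. Hence the right side is $2^{-p}$-close to $(U_m,Z)$.
\end{proof}

For $\Delta=1$, leakage costs only its length. An extractor for entropy $k_0$ tolerates leakage $r$ at entropy $k_0+r$, because fixing $r$ affine functions leaves an affine source of entropy at least $k_0$.

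\subsection{Setting the Parameters}

In both proofs, $s$ and $\eps_0$ are as in Lemma~\ref{lem:long}, and $r=(t+1)m$. It suffices to construct the function $F_0$ in that lemma and to check its bound on $k$. All lengths will be at most $n$, so the running time is a fixed polynomial in $n$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $B=2t\log(n/\eps)$, so that $K=B^C$. The hypothesis gives $2^\Delta\le K^\Delta\le n$, and hence $\Delta\le B$. Both $s$ and $\log(1/\eps_0)$ are at most $B^{O(1)}$. No implied constant in this proof depends on $C$.

We apply Proposition~\ref{prop:combine} with output length $s$ and error $\eps_0$. Take the selector of Lemma~\ref{lem:bins} with failure probability $\eps_0/8$. Increase its cost, if necessary, to at least $s+\log(32tn/\eps_0)$. Its width, cost, and degree $d$ are $B^{O(1)}$, whatever its row length. Therefore the number $\ell$ in the proposition is $B^{O(1)}$, and row length $\ell$ is available at entropy $B^{O(1)}$.

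For any leakage $r'$, Theorem~\ref{thm:breaker} supplies the required breaker at every input length $N$ with $(r'+1)B^{O(\Delta)}\le N\le n$. So there is an absolute constant $C_1$ such that entropy $(r'+1)B^{C_1\Delta}$ suffices for an extractor with $s$ output bits, error $\eps_0$, and leakage $r'$. Take $C\ge2C_1$.
\begin{itemize}
\item If $\Delta\ge2$, then $K^{\Delta-1}\ge B^{C_1\Delta}$, so $k\ge(r+1)B^{C_1\Delta}$. Use $r'=r$.
\item If $\Delta=1$, then $k\ge r+B^{C_1}$. Use $r'=0$ and the remark after Lemma~\ref{lem:long}.
\end{itemize}
In both cases $k\ge r+K\ge r+t+C_0\lceil\log(2n/\eps)\rceil$ for large $C$. Lemma~\ref{lem:long} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Let $\eps=2^{-E}$ and $\Lambda=(2t/\rho)\log(2n/E)$. Since $E\ge\log n$, both $s$ and $\log(1/\eps_0)$ are at most $E\Lambda^{O(1)}$.

Apply Proposition~\ref{prop:combine} at entropy $\rho n$, with $\Delta=1$, output length $s$, error $\eps_0$, and no leakage. Use the selector of Lemma~\ref{lem:dense} with failure probability $\eps_0/8$, increasing its cost as before if necessary. Use the breaker of Lemma~\ref{lem:affbreaker}. The selector has width $(2/\rho)^{O(1)}$ and constant degree. Hence its seed length, its cost, the number $\ell$, and the input length of the breaker are all at most $E\Lambda^c$, for a constant $c$ that does not depend on $C$. The same bound holds for the term $t+C_0p$ in Lemma~\ref{lem:long}.

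The remaining hypotheses require these quantities to be at most $(\rho/2)^{c'}n$, for another absolute constant $c'$. Since $\Lambda\le2C(2t/\rho)^2$, we have
\[
 E\Lambda^c\le(2C)^c(\rho/2t)^{C-2c}\,n\le(\rho/2)^{c'}n
\]
once $C$ is large enough. We obtain an extractor $F_0$ for entropy $\rho n$. It tolerates leakage $r$ at entropy $k\ge r+\rho n$, so Lemma~\ref{lem:long} applies.
\end{proof}

\end{document}
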